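\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{New Upper Bound for the Dimension of Hyperbolic Coxeter Polytopes of Finite Volume
\footnote{Mathematics Subject Classification 2020: 20F55, 51M20, 52C17, 52C22. \newline
Keywords and phrases: Coxeter polytope, density, horoball, hyperball, reflection group.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the densities of ball arrangements attached to a Coxeter tiling of hyperbolic $n$-space. We show that no Coxeter polytope of finite volume exists for $n\ge 35$. This lowers the dimension bound $995$ of Prokhorov and Khovanskii (1986) to $34$, with no compactness or arithmeticity assumption. The proof estimates the ratio of surface area to volume of the polytope in two incompatible ways, from above by hyperballs of different types around the mirrors, and from below by horoballs centered at an ideal vertex.
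\end{abstract}

\section{Introduction}

Let $\HH^n$ denote hyperbolic space of dimension $n$ and curvature $-1$. A \emph{Coxeter polytope} $P\subset\HH^n$ is a convex polytope whose dihedral angles all have the form $\pi/m$ with an integer $m\ge2$. The reflections in its facets generate a discrete group $W$, and the images of $P$ under $W$ tile the space. If $P$ has finite volume, then it is either compact or has some of its vertices at infinity. Spherical and Euclidean Coxeter polytopes exist in every dimension. In the hyperbolic case, it is a long-standing problem to find the dimensions in which polytopes of finite volume occur, see the survey \cite{V85}.

Vinberg and Kaplinskaya \cite{VK} completed a series of examples for $n\le19$, and Borcherds \cite{Bor} found one for $n=21$. The general nonexistence results date from the 1980s \cite{V84}, \cite{Pr}, \cite{Kh}.

\begin{theorem}[E.~B.~Vinberg; M.~N.~Prokhorov and A.~G.~Khovanskii]
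There is no compact Coxeter polytope in $\HH^n$ for $n\ge30$, and no Coxeter polytope of finite volume for $n\ge996$.
\end{theorem}

Both proofs are combinatorial. They combine a study of Coxeter diagrams with Nikulin's inequality \cite{Ni} on the average complexity of low-dimensional faces. Ideal vertices need not be simple, and this accounts for the large gap between the two bounds.

To our knowledge, the second bound has been improved only under additional hypotheses. Arithmetic reflection groups do not exist for $n\ge30$ \cite{V84}. For reflection groups of integral quadratic forms the largest dimension is $21$, by Esselmann \cite{Es}. Right-angled polytopes of finite volume do not exist for $n\ge13$, by Dufour \cite{Du}. The problem of a comparable bound for arbitrary polytopes with ideal vertices has remained open.

Our approach resembles a construction for ball packings. Kozma and Szirmai \cite{KSz} place horoballs at the ideal vertices of a Coxeter simplex and spread them over the space by the Coxeter group. They compute the density in a single cell by Bolyai's volume formulas, and then compare the densities as the types of the balls vary. We compute densities in an unknown polytope, and use them as an obstruction. Besides horoballs we use hyperballs around the mirrors of $W$ (cf.\ \cite{Sz}), and we allow them to overlap. The restriction on the dihedral angles controls how the overlaps depend on the type.

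Several ingredients are borrowed. Our mean value formulas are obtained by unfolding, as are those of Siegel \cite{Si} and Rogers \cite{Ro}. Averaging a positive quantity over pairs of objects is the principle of the linear programming bounds \cite{CE}, and the trace inequality for Gram matrices is Welch's \cite{We}. Taking the divergence of a Busemann gradient is the usual proof of the linear isoperimetric inequality in $\HH^n$. The neighborhood of a random point in a Coxeter polytope was studied, in fixed dimension, by Raimbault \cite{Ra}.

In this paper we prove that \emph{$\HH^n$ contains no Coxeter polytope of finite volume if $n\ge35$} (Theorem \ref{thm:main}). This decides the existence problem in all dimensions from $35$ to $995$. We do not determine the exact largest dimension.

\section{Hyperbolic Geometry in Dimension $n$}

We first fix notation. The standard facts about reflection groups that we use can be found in \cite{V85}.

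\subsection{The Lorentzian Model}

Equip $\mathbb{R}^{n+1}$ with the form $\langle x,z\rangle=-x^0z^0+x^1z^1+\dots+x^nz^n$, and let
\[
\HH^n=\{x:\langle x,x\rangle=-1,\ x^0>0\}.
\]
Let $M$ be a hyperplane and $x\notin M$. We orient the unit normal $e$ of $M$ so that
\[
y=-\langle x,e\rangle=\sinh d(x,M)>0,
\]
and call $y$ the \emph{height} of $M$ at $x$. The vector $u=e-yx$ is tangent to $\HH^n$ at $x$. For a second hyperplane $M'$ with data $e',y',u'$ we put $s=\langle e,e'\rangle$. Then
\begin{equation}\label{eq:uu}
\langle u,u'\rangle=s+yy'.
\end{equation}
The number $\sigma=|s|$ does not depend on $x$. It is the cosine of the angle between the hyperplanes if they meet, and it is at least $1$ otherwise.

Any $N$ hyperplanes not passing through $x$ satisfy
\begin{equation}\label{eq:two}
\sum_{M,M'}(s+yy')\ge0,\qquad\qquad N^2\le n\sum_{M,M'}s^2,
\end{equation}
where the sums run over ordered pairs, including those with $M=M'$. The first sum is $|\sum u|^2$ by \eqref{eq:uu}. For the second inequality, the Gram matrix of the normals has trace $N$ and at most $n$ positive eigenvalues $\lambda_i$. Hence $N^2\le(\sum\lambda_i)^2\le n\sum\lambda_i^2\le n\sum s^2$.

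\subsection{Horoballs and Hyperballs in $\HH^n$}

Let $v$ be a vector with $\langle v,v\rangle\le0$ and $v^0>0$. The sublevel sets of $Y(x)=-\langle x,v\rangle$ are the horoballs centered at $v$ if $\langle v,v\rangle=0$, and ordinary balls otherwise. The gradient of $\log Y$ is
\begin{equation}\label{eq:X}
X(x)=x-\frac{v}{Y(x)}.
\end{equation}
We have $|X|^2=1+\langle v,v\rangle/Y^2$ and $\Delta Y=nY$. Therefore
\begin{equation}\label{eq:div}
|X|\le1,\qquad \operatorname{div}X=n-|X|^2\ge n-1.
\end{equation}

The \emph{hyperball of type $h$} around $M$ is the set of points at which $M$ has height at most $h$. Throughout the paper
\[
\nu=\frac{n-3}{2},\qquad \rho(y)=(1+y^2)^{\nu+1/2},
\]
\[
D_s(y,y')=\max\{0,\ 1-s^2+y^2+y'^2-2syy'\}.
\]
The points on one side of $M$ are $x=\sqrt{1+y^2}\,z-ye$ with $z\in M$ and $y>0$. In these coordinates the volume element is
\begin{equation}\label{eq:bolyai}
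\rho(y)\,dy\,dz,
\end{equation}
which is Bolyai's formula for hyperballs.

We need the corresponding formula for two hyperplanes. Fix unit normals $e,e'$ with $\langle e,e'\rangle=\sigma\ge0$, and let $\eta=-\langle x,e\rangle$, $\eta'=-\langle x,e'\rangle$ be the signed heights. If $\sigma\ne1$, the projection $z$ of $x$ to the span of $e,e'$ satisfies
\[
\langle z,z\rangle=\frac{\eta^2+\eta'^2-2\sigma\eta\eta'}{1-\sigma^2},\qquad dz=\frac{d\eta\,d\eta'}{|1-\sigma^2|^{1/2}}.
\]
There are three cases.
\begin{enumerate}
\item If $\sigma<1$, then $x=z+r\xi$ with $\xi\in M\cap M'$ and $r^2=1+\langle z,z\rangle$. The volume element is $r^{n-3}dz\,d\xi$.
\item If $\sigma>1$, then $x=z+r\xi$, where $\xi$ is a unit vector orthogonal to $e,e'$ and $r^2=-1-\langle z,z\rangle$. The volume element is again $r^{n-3}dz\,d\xi$.
\item If $\sigma=1$, take upper half-space coordinates $(x_1,\xi,\tau)$, $\tau>0$, in which the hyperplanes are $x_1=0$ and $x_1=1$. Then $\eta=x_1/\tau$ and $\eta'=(x_1-1)/\tau$. The volume element is $(\eta-\eta')^{n-3}d\eta\,d\eta'\,d\xi$.
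\end{enumerate}
In all three cases the volume element equals
\begin{equation}\label{eq:pairvol}
c_\sigma\,D_\sigma(\eta,\eta')^\nu\,d\eta\,d\eta'\,d\xi,
\end{equation}
where $c_1=1$ and $c_\sigma=|1-\sigma^2|^{-\nu-1/2}$ for $\sigma\ne1$. In the first case $(\eta,\eta')$ ranges over the plane. In the other two it ranges over one of the two components of $\{D_\sigma>0\}$, and these are exchanged by changing both signs. An isometry that fixes $e$ and $e'$ acts only on the coordinate $\xi$.

\section{Ball Arrangements of Coxeter Tilings}

Suppose that $P\subset\HH^n$ is a Coxeter polytope of finite volume with $n\ge35$, so that $\nu\ge16$. The \emph{mirrors} are the fixed hyperplanes of all the reflections in $W$. From now on $M$ and $M'$ range over the mirrors. For a $W$-invariant function $F$ we put
\[
\E F=\frac1{\vol P}\int_PF,\qquad\text{and we let}\qquad\kappa=\frac{\area\partial P}{\vol P}.
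\]
Let $N_h(x)$ be the number of mirrors of height at most $h$ at $x$. Thus $\E N_h$ is the density of the arrangement of hyperballs of type $h$.

We have $\E N_h^2<\infty$ for every $h$. Indeed, $N_h$ is bounded on compact sets, and $P$ is the union of a compact set and finitely many cusps. Place an ideal vertex at infinity in the upper half-space. The mirrors meeting a sufficiently small horoball there are those of a Euclidean reflection group, and they form finitely many equally spaced parallel families. So $N_h=O(\tau)$ in the cusp, while the volume element has the factor $\tau^{-n}$.

For almost every point $z$ of a mirror, and either unit normal $e$, exactly one element of $W$ takes $(z,e)$ to a point of $\partial P$ with its outward normal. By \eqref{eq:bolyai}, a nonnegative $W$-invariant function $F(x,M)$ therefore satisfies
\begin{equation}\label{eq:unfold}
\E\sum_MF(x,M)=\frac1{\vol P}\int_{\partial P}\int_0^\infty F\bigl(\sqrt{1+y^2}\,z-ye_z,\,M_z\bigr)\rho(y)\,dy\,dz.
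\end{equation}
Here $M_z$ is the mirror through $z$, and $e_z$ is the outward normal. In particular,
\begin{equation}\label{eq:one}
\E\sum_Mf(y)=\kappa\int_0^\infty f(y)\rho(y)\,dy.
\end{equation}

If two mirrors meet, then the mirrors containing their intersection form a \emph{pencil} of $m\ge2$ hyperplanes, with consecutive angles $\pi/m$. For a function $g(y,y',s)$ define
\[
\cI_\sigma(g)=\int_0^\infty\!\!\int_0^\infty\bigl(g(y,y',\sigma)D_\sigma^\nu+g(y,y',-\sigma)D_{-\sigma}^\nu\bigr)\,dy\,dy',
\]
\[
\cJ_m(g)=\sum_{j=1}^{m-1}c_{\sigma_j}\,\cI_{\sigma_j}(g),\qquad\sigma_j=\Bigl|\cos\frac{j\pi}{m}\Bigr|.
\]

\begin{lemma}\label{lem:pairs}
There are constants $\alpha_m\ge0$ for $m\ge2$, and $\beta_\sigma\ge0$ for countably many $\sigma\ge1$, such that
\begin{equation}\label{eq:pairs}
\E\sum_{M\ne M'}g(y,y',s)=\sum_{m\ge2}\alpha_m\cJ_m(g)+\sum_{\sigma\ge1}\beta_\sigma\cI_\sigma(g)
\end{equation}
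for every locally bounded Borel function $g$ that vanishes for large $y+y'$. The term with index $m$ comes from the pencils of $m$ mirrors, and the last sum from the disjoint pairs.
\end{lemma}

\begin{proof}
Since $|s+yy'|\le|u||u'|$ and $\E N_h^2<\infty$, the left side converges absolutely, and we may assume $g\ge0$. Partition the pairs according to their pencils, with each disjoint pair forming a class of its own.

Let $L$ be one class and $W_L$ its stabilizer. The subgroup $W_L^0$ fixing the normals of all mirrors of $L$ has finite index in $W_L$. The $W$-orbit of $L$ contributes
\[
\frac{1}{[W_L:W_L^0]\vol P}\int_{W_L^0\backslash\HH^n}\ \sum_{(M,M')\in L}g
\]
to the left side. Apply \eqref{eq:pairvol} to each pair. Integration over $\xi$ modulo $W_L^0$ gives a constant that depends only on $L$. This constant is finite, again because $\E N_h^2<\infty$ for all $h$.

Passing to positive heights replaces $(\eta,\eta',\sigma)$ by $(|\eta|,|\eta'|,\sigma\operatorname{sgn}(\eta\eta'))$, and leaves $D$ unchanged. Hence the remaining integral is $2c_\sigma\cI_\sigma(g)$ if $\sigma<1$, and $c_\sigma\cI_\sigma(g)$ if $\sigma\ge1$. Summing over the orbits gives \eqref{eq:pairs}.
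\end{proof}

We call a pair of distinct mirrors \emph{rectangular} if it forms a pencil with $m=2$. All other pairs, including the disjoint ones, are called \emph{oblique}. With $\omega=2\alpha_2$ we have
\begin{equation}\label{eq:rect}
\E\sum_{\text{rectangular}}g=\omega\int_0^\infty\!\!\int_0^\infty g(y,y',0)D_0^\nu\,dy\,dy'.
\end{equation}

\subsection{Oblique Pairs}

The constants in Lemma \ref{lem:pairs} do not depend on $g$. An inequality for hyperballs of one type thus gives information about the other types. We use types between $1/2$ and $3/5$ to bound the oblique overlaps of hyperballs of type at most $1/3$.

\begin{proposition}\label{prop:oblique}
Put $\Theta=(\omega+2\kappa)/0.99$. For every bounded Borel function $f(y,y')\ge0$ supported in $[0,1/3]^2$,
\[
\E\sum_{\text{\rm oblique}}\max\{4s^2,1\}\,f(y,y')\le\Theta\,\cI_{1/2}(f).
\]
\end{proposition}

\begin{proof}
Write $p=yy'$ and $Q=[1/2,3/5]^2$, so that $1/4\le p\le0.36$ on $Q$. Let $g_0=-(s+p)\mathbf 1_Q$ and $g_1=\max\{4s^2,1\}f$. Put
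\[
A(\sigma)=\cI_\sigma(g_0)=\iint_Q\bigl((\sigma-p)D_{-\sigma}^\nu-(\sigma+p)D_\sigma^\nu\bigr),\qquad A_0=\iint_Qp\,D_0^\nu.
\]

\emph{Step 1: the larger hyperballs.} Apply the first inequality of \eqref{eq:two} to the mirrors with height in $[1/2,3/5]$, and average. By \eqref{eq:one} and \eqref{eq:rect},
\[
\E\sum_{\text{oblique}}g_0\le\omega A_0+\kappa\int_{1/2}^{3/5}(1+y^2)^{\nu+3/2}dy.
\]
For $\nu=16$, inserting the factor $2y\ge1$ bounds the last integral by $(1.36^{18.5}-1.25^{18.5})/18.5<13$, while
\[
A_0=\frac{1.72^{18}-2\cdot1.61^{18}+1.5^{18}}{4\cdot17\cdot18}>6.7.
\]
The ratio of the integral to $A_0$ decreases with $\nu$, because $1+y^2\le1.36$ and $D_0\ge1.5$ on $Q$. Hence for all $\nu\ge16$,
\begin{equation}\label{eq:outer}
\E\sum_{\text{oblique}}g_0\le(\omega+2\kappa)A_0.
\end{equation}

\emph{Step 2: the angle $\pi/3$.} On $Q$ we have $(y-y')^2\le3(p-1/4)$, that is, $D_{-1/2}\le6p$. Since $D_{1/2}=D_{-1/2}-2p$, it follows that
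\begin{equation}\label{eq:small}
\frac{(1/2+p)D_{1/2}^\nu}{(1/2-p)D_{-1/2}^\nu}\le\frac{0.86}{0.14}\Bigl(\frac23\Bigr)^{16}<0.01.
\end{equation}
With $r=p-1/4\in[0,0.11]$ we also have $D_{-1/2}=D_0+r$ and $D_0\le1.72$. Thus
\[
\Bigl(\frac{D_{-1/2}}{D_0}\Bigr)^\nu\ge\Bigl(1+\frac r{1.72}\Bigr)^{16}\ge\frac{1+4r}{1-4r}=\frac{p}{1/2-p}.
\]
In the second inequality the left side is log-concave and the right side is log-convex, so it suffices to check the endpoints. There is equality at $r=0$, and at $r=0.11$ the two sides are $2.69\dots$ and $2.57\dots$. We conclude that
\begin{equation}\label{eq:Ahalf}
A(1/2)\ge0.99\iint_Q(1/2-p)D_{-1/2}^\nu\ge0.99A_0.
\end{equation}

By Lemma \ref{lem:pairs}, \eqref{eq:outer} and \eqref{eq:Ahalf}, it now suffices to prove
\begin{equation}\label{eq:goal}
\frac{\cJ(g_0)}{A(1/2)}-\frac{\cJ(g_1)}{\cI_{1/2}(f)}\ge0
\end{equation}
for $\cJ=\cI_\sigma$ with $\sigma\ge1$, and for $\cJ=\cJ_m$ with $m\ge3$. (If $\cI_{1/2}(f)=0$, then $f=0$ almost everywhere and there is nothing to prove.) Denote the left side of \eqref{eq:goal} for $\cJ=\cI_\sigma$ by $G(\sigma)$.

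\emph{Step 3: the range $\sigma\ge1/2$.} Let $t=\sigma-1/2\ge0$, and put
\[
q_0=\max\Bigl\{0,\,1-\frac23\sigma t\Bigr\},\qquad q_1=\max\Bigl\{0,\,1-\frac{12}{13}\Bigl(\sigma+\frac5{18}\Bigr)t\Bigr\}.
\]
We use the identity $D_{\pm\sigma}=\max\{0,\,D_{\pm1/2}-t(\sigma+1/2\pm2p)\}$.

On $Q$ we have $D_{-1/2}\ge3/2$ and $p\ge1/4$. Hence $D_{-\sigma}\ge q_0D_{-1/2}$ and $\sigma-p\ge(1+4t)(1/2-p)$. As long as $D_{-\sigma}>0$, both $(\sigma+p)/(\sigma-p)$ and $D_\sigma/D_{-\sigma}=\max\{0,1-4\sigma p/D_{-\sigma}\}$ are nonincreasing in $\sigma$. If $D_{-\sigma}=0$, then also $D_\sigma=0$. Comparing integrands, we obtain
\[
A(\sigma)\ge(1+4t)\,q_0^\nu\,A(1/2).
\]
On $[0,1/3]^2$ we have $D_{\pm1/2}\le13/12$ and $p\le1/9$, so $D_{\pm\sigma}\le q_1D_{\pm1/2}$. As $4\sigma^2\le(1+4t)(1+t)$, this gives
\[
\cI_\sigma(g_1)\le(1+4t)(1+t)\,q_1^\nu\,\cI_{1/2}(f).
\]
If $q_1>0$, then $q_0-q_1=\frac{10}{39}(\sigma+1)t\ge\frac5{13}t$. Since $q_1\le1$, in all cases
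\[
q_0^\nu\ge\Bigl(1+\frac{5t}{13}\Bigr)^{16}q_1^\nu\ge(1+6t+17t^2)\,q_1^\nu.
\]
The factor $1+6t+17t^2$ is at least $1+t$, and it is at least $2(1+t)$ when $t\ge1/5$. Therefore
\begin{equation}\label{eq:G}
G(\sigma)\ge0\quad(\sigma\ge1/2),\qquad\qquad G(\sigma)\ge0.9\,q_0^\nu\quad(\sigma\ge0.7).
\end{equation}
This proves \eqref{eq:goal} for disjoint pairs and for $m=3$.

\emph{Step 4: pencils with $m\ge4$.} We must show that $\sum_jc_{\sigma_j}G(\sigma_j)\ge0$. If $\sigma<1/2$, then for all $y,y'\ge0$,
\[
\frac{D_{\pm\sigma}}{1-\sigma^2}=1+\frac{y^2+y'^2\mp2\sigma p}{1-\sigma^2}\le\frac43D_{-1/2},
\]
and so $c_\sigma D_{\pm\sigma}^\nu\le c_{1/2}D_{-1/2}^\nu$. This gives $c_\sigma\cI_\sigma(g_1)\le2c_{1/2}\cI_{1/2}(f)$. Using $D_\sigma\le D_{-\sigma}$, the bound $2p\le5.2\,(1/2-p)$ on $Q$, and \eqref{eq:Ahalf}, we also get
\[
-c_\sigma A(\sigma)\le c_{1/2}\iint_Q2p\,D_{-1/2}^\nu\le6c_{1/2}A(1/2).
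\]
Thus the terms with $\sigma_j<1/2$ have sum at least $-8mc_{1/2}$.

By \eqref{eq:G} the other terms are nonnegative. Those with $j=1$ and $j=m-1$ together contribute at least $1.8\,c_{1/2}B^\nu$, where
\[
B=\frac{3q_0}{4\sin^2(\pi/m)}
\]
and $q_0$ is evaluated at $\sigma=\cos(\pi/m)$. For $m=4$ we have $q_0>0.9$, so $B>1.35$. For $m\ge5$ we have $q_0\ge2/3$, so $B\ge m^2/(2\pi^2)\ge m/4$. In both cases $1.8B^\nu\ge1.8B^{16}\ge8m$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{The Upper Bound from Hyperballs}

We now fix the type
\[
h=\sqrt{\frac{11}{3(n-2)}}\le\frac13,
\]
and consider the three volumes
\[
I=\int_0^h\rho,\qquad J=\iint_{[0,h]^2}D_0^\nu,\qquad U=\iint_{[0,h]^2}\bigl(D_{1/2}^\nu+D_{-1/2}^\nu\bigr).
\]

\begin{lemma}\label{lem:numbers}
For every $n\ge35$,
\[
2.09h\le I\le2.17h,\qquad J\ge3.98h^2,\qquad nU\le35\cdot0.213h^2.
\]
\end{lemma}

\begin{proof}
Substitute $y=ht$ and $y'=ht'$. For $a\ge0$ the expression $(1+ah^2)^{(n-2)/2}$ increases with $n$ to the limit $e^{11a/6}$. Its power with exponent $(n-3)/(n-2)$ increases as well. Hence $I/h$ and $J/h^2$ increase with $n$, and $I/h\le\int_0^1e^{11t^2/6}dt=2.167\dots$.

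Next let $D=3/4+h^2(t^2+t'^2\pm tt')$, which lies in $[3/4,13/12]$. Treating $n$ as a real variable, we find
\[
\frac{d}{dn}\log(nD^\nu)\le\frac1{35}+\frac12\log D-\frac{16}{33}\Bigl(1-\frac3{4D}\Bigr).
\]
The right side increases with $D$ on this interval, and is negative at $D=13/12$. So $nU/h^2$ decreases with $n$.

It remains to treat $n=35$, where $h=1/3$ and $\nu=16$. Put
\[
K_j=\int_0^1(1+t^2)^jdt,\qquad L_j=\int_{-1}^1(1+t+t^2)^jdt.
\]
Then $K_0=1$ and $L_0=2$, and integration by parts gives
\[
(2j+1)K_j=2^j+2jK_{j-1},\qquad(4j+2)L_j=3^{j+1}+1+3jL_{j-1}.
\]
By homogeneity, the integral of $(t^2+t'^2)^j$ over $[0,1]^2$ is $K_j/(j+1)$, and that of $(t^2+tt'+t'^2)^j$ over $[0,1]\times[-1,1]$ is $L_j/(j+1)$. The binomial theorem now gives the values in Table \ref{tab:data}.
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{2.3}
\begin{tabular}{|c|c|c|}
\hline
Quantity & Expansion & Value\\
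\hline
$I/h$ & $\displaystyle\sum_{j\ge0}\binom{33/2}{j}\frac{1}{9^j(2j+1)}$ & $2.0930\dots$\\
$J/h^2$ & $\displaystyle\sum_{j=0}^{16}\binom{16}{j}\frac{K_j}{9^j(j+1)}$ & $3.981\dots$\\
$U/h^2$ & $\displaystyle\Bigl(\frac34\Bigr)^{16}\sum_{j=0}^{16}\binom{16}{j}\Bigl(\frac4{27}\Bigr)^j\frac{L_j}{j+1}$ & $0.2127\dots$\\[2mm]
\hline
\end{tabular}
\caption{Data for hyperballs of type $1/3$ in $\HH^{35}$.}
\label{tab:data}
\end{table}

\begin{proposition}\label{prop:upper}
We have $\kappa\le0.913\,n/h$ and $\omega\le1.05\,n\kappa/h$.
\end{proposition}

\begin{proof}
Put $S=\E N_h^2$. By \eqref{eq:one} we have $\E N_h=\kappa I$. The Cauchy--Schwarz inequality and \eqref{eq:rect} give, respectively,
\begin{equation}\label{eq:S}
\kappa^2I^2\le S,\qquad\qquad\kappa I+\omega J\le S.
\end{equation}
Apply the second inequality of \eqref{eq:two} to the mirrors of height at most $h$, and average. Rectangular pairs have $s=0$. So Proposition \ref{prop:oblique}, Lemma \ref{lem:numbers} and \eqref{eq:S} yield
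\begin{align*}
S&\le n\kappa I+\frac n4\Theta U\le n\kappa I+1.883h^2(\omega+2\kappa)\\
&\le n\kappa I+0.4732\,(S-\kappa I)+0.602\,\kappa I.
\end{align*}
It follows that $S\le1.9\,(n+1/7)\,\kappa I\le1.908\,n\kappa I$. Using \eqref{eq:S} again, we obtain
\[
\kappa\le\frac{1.908\,n}{2.09h}\le\frac{0.913\,n}{h},\qquad
\omega\le\frac{1.908\cdot2.17\,n\kappa}{3.98h}\le\frac{1.05\,n\kappa}{h}.\qedhere
\]
\end{proof}

\subsection{The Lower Bound from Horoballs}

Let $v$ represent an ideal vertex of $P$. If $P$ is compact, let $v$ be any point of $P$. The polytope $P$ is the Dirichlet--Voronoi cell of each of its interior points with respect to the $W$-orbit of that point. Passing to the limit, we get
\begin{equation}\label{eq:voronoi}
-\langle x,v\rangle\le-\langle x,wv\rangle\qquad(x\in P,\ w\in W).
\end{equation}
In other words, among the images of a horoball centered at $v$, the original one is nearest to every point of $P$. Define $X$ on $P$ by \eqref{eq:X}, and extend it to the other cells by $W$.

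The divergence theorem for $X$ gives $\kappa\ge n-1$, which is too weak for our purpose. We strengthen it by comparing $X$ with the normals of all nearby mirrors at once.

\begin{lemma}\label{lem:horoball}
For $k>0$, let $Z(x)$ be the sum of the vectors $u$ over the mirrors of height at most $k$ at $x$. Then
\[
\bigl(\E|Z|^2\bigr)^{1/2}\ge(n-1)\int_0^k(1+y^2)^\nu dy-\kappa\int_0^ky\rho(y)\,dy.
\]
\end{lemma}

\begin{proof}
Let $z\in\partial P$ have outward normal $e$. Since $v$ lies in the closure of $P$, we have $\langle v,e\rangle\le0$. Put
\[
b(z)=\langle X(z),e\rangle=\frac{-\langle v,e\rangle}{-\langle v,z\rangle}\ge0.
\]
By \eqref{eq:div} and the divergence theorem,
\begin{equation}\label{eq:flux}
\int_{\partial P}b(z)\,dz\ge(n-1)\vol P.
\end{equation}
The cusps contribute no boundary term, since $X$ is bounded and the areas of their cross-sections tend to zero.

Let $x=\sqrt{1+y^2}\,z-ye$ lie in the cell $wP$, and write $v'=wv$. By \eqref{eq:voronoi} we have $\langle z,v-v'\rangle\ge0$ and $\langle x,v-v'\rangle\le0$. Hence $\langle e,v-v'\rangle\ge0$. Thus
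\[
-\langle v',e\rangle\ge-\langle v,e\rangle\ge0,\qquad
0<-\langle v',x\rangle\le-\langle v,x\rangle\le-\sqrt{1+y^2}\,\langle v,z\rangle.
\]
For the vector $u=e-yx$ of the mirror $M_z$ this gives
\[
\langle X(x),u\rangle+y=\frac{-\langle v',e\rangle}{-\langle v',x\rangle}\ge\frac{b(z)}{\sqrt{1+y^2}}.
\]
Insert this into \eqref{eq:unfold}, and use \eqref{eq:one} and \eqref{eq:flux}. It follows that $\E\langle X,Z\rangle$ is at least the right side of the asserted inequality. Finally, $\E\langle X,Z\rangle\le(\E|Z|^2)^{1/2}$ because $|X|\le1$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\omega\le1.05\,n\kappa/h$, then $\kappa>0.913\,n/h$.
\end{proposition}

\begin{proof}
Suppose that $\kappa\le0.913\,n/h$, and take $k=2h/5$ in Lemma \ref{lem:horoball}. Then
\[
k^2=\frac{44}{75(n-2)}\le\frac4{225},\qquad nk^2\le0.623,\qquad\kappa k\le0.3652\,n,\qquad\omega\le\frac{0.42\,n\kappa}{k}.
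\]
We have $\rho(kt)\le e^{22t^2/75}$. As in Lemma \ref{lem:numbers}, $(1+k^2t^2)^\nu$ increases with $n$. Therefore
\begin{align*}
\int_0^k(1+y^2)^\nu dy&\ge k\int_0^1\Bigl(1+\frac{4t^2}{225}\Bigr)^{16}dt\ge1.1\,k,\\
\int_0^ky\rho(y)\,dy&\le k^2\int_0^1te^{22t^2/75}dt\le0.582\,k^2,\\
\int_0^k(1+y^2)\rho(y)\,dy&\le k\int_0^1\Bigl(1+\frac{4t^2}{225}\Bigr)e^{22t^2/75}dt\le1.115\,k.
\end{align*}
The three integrals in $t$ are $1.102\dots$, $0.5810\dots$ and $1.114\dots$.

Lemma \ref{lem:horoball} now gives
\[
\bigl(\E|Z|^2\bigr)^{1/2}\ge k\bigl(1.1(n-1)-0.582\cdot0.3652\,n\bigr)\ge0.887\,k\,(n-5/4).
\]
Since $(n-5/4)^2\ge(n-2)(n-1/2)$ and $n\ge35$, we obtain
\begin{equation}\label{eq:Zlower}
\E|Z|^2\ge0.887^2\cdot\frac{44}{75}\Bigl(n-\frac12\Bigr)>0.454\,n.
\end{equation}

On the other hand, by \eqref{eq:uu} and \eqref{eq:one},
\[
\E|Z|^2=\kappa\int_0^k(1+y^2)\rho(y)\,dy+\E\sum_{M\ne M'}s+\E\sum_{M\ne M'}yy',
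\]
where the sums run over mirrors of height at most $k$. The middle term is nonpositive by Lemma \ref{lem:pairs}, because $D_\sigma\le D_{-\sigma}$ for $\sigma\ge0$.

To bound the last term, note that on $[0,k]^2$
\[
D_0^\nu\le\rho(y)\rho(y'),\qquad\frac{D_{\pm1/2}}{D_0}\le1-\frac{1/4-k^2}{1+2k^2}\le0.776,
\]
and that $2\cdot0.776^{16}<0.035$. Also $\omega+0.035\,\Theta\le1.036\,\omega+0.071\,\kappa\le0.44\,n\kappa/k$. By \eqref{eq:rect} and Proposition \ref{prop:oblique},
\[
\E\sum_{M\ne M'}yy'\le(\omega+0.035\,\Theta)\,(0.582\,k^2)^2\le0.44\cdot0.582^2\,nk^2\,\kappa k\le0.095\,\kappa k.
\]
Altogether $\E|Z|^2\le1.21\,\kappa k<0.442\,n$, which contradicts \eqref{eq:Zlower}.
\end{proof}

\section{Discussion}

We have bounded the ratio of surface area to volume of a Coxeter polytope from both sides. For $n\ge35$, Propositions \ref{prop:upper} and \ref{prop:lower} contradict each other. So the polytope assumed at the start of Section 3 does not exist, and we have proved our main result.

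\begin{theorem}\label{thm:main}
For $n\ge35$ there is no Coxeter polytope of finite volume in $\HH^n$. Equivalently, for $n\ge35$ no discrete group of isometries of $\HH^n$ generated by reflections has finite covolume.
\end{theorem}

\begin{remark}
The proof uses no classification of Coxeter diagrams and no count of faces. The dihedral angles enter only through the equal spacing of the mirrors in a pencil. For this reason non-simple ideal vertices cause no loss.
\end{remark}

Theorem \ref{thm:main} replaces the bound $995$ of \cite{Pr}, \cite{Kh} by $34$. It does not improve Vinberg's bound $29$ for compact polytopes or for arithmetic groups. Together with Borcherds' example \cite{Bor}, it gives the following.

\begin{corollary}
The largest dimension $n_{\max}$ of a hyperbolic Coxeter polytope of finite volume satisfies
\[
21\le n_{\max}\le34.
\]
\end{corollary}

The dimensions $20$ and $22,\dots,34$ are left undecided. We counted mirrors with constant weights on three intervals of heights, in order to keep the estimates elementary. Weights that vary with the height may exclude a few more dimensions. It would be interesting to know whether the densities of triple overlaps of hyperballs can bring the bound down to $29$, or below it.

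\end{document}
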